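\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title{A geometry for matrices of non-integer size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every real $n$ we define a space of symmetric $n\times n$ matrices, taken up to permutations of the indices, and we find all its points for $n\ge0$. The definition asks only that the entries be bounded and that the mean of a square be non-negative. For a positive integer $n$ it gives the ordinary matrices, and for any other $n>1$ only the replica symmetric ones. For $0<n<1$ it gives exactly the limits of Parisi's hierarchical matrices, with block sizes between $n$ and $1$, and for $n=0$ their mixtures. Thus the hierarchical ansatz is a consequence of the definition. This fails for every $n<0$. We also prove that the positive semidefinite $0\times0$ matrices are the overlap arrays that are stochastically stable for all powers of the overlap.
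\end{abstract}

\section{Introduction}

For about fifty years the replica method has worked with $n\times n$ matrices whose size is not an integer \cite{MPV}. In \cite{P} Parisi asked for a mathematical meaning of two objects: the space $R^n$ with real $n$, and the space of the matrices that act on it. For the second one he gave a list of prescriptions, and stressed that they are arbitrary:
\begin{itemize}
\item only matrices made of nested blocks are considered, and the blocks of each generation are all alike;
\item the sizes of the blocks are real numbers, which for $n<1$ are taken between $n$ and $1$, in the reversed order;
\item when the number of generations diverges, the matrix is replaced by a function $q(x)$.
\end{itemize}

Much of what these rules predict has since been proved, notably the free energy of the Sherrington--Kirkpatrick (SK) model \cite{G,T1} and ultrametricity \cite{Pan}. The proofs go around the matrices. They do not say what a general matrix of size $1/2$ is, or whether the prescriptions leave some of them out.

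Here we give a single definition, valid for all real $n$, in which blocks and trees are not mentioned. Our main result (Theorem \ref{main}) lists all the points of the resulting space for $n\ge0$, and the three prescriptions follow from it. The reason is a count. Among $k$ indices in general position, each one needs at least one unit of room for the indices that resemble it, and one of them needs more; the total room is $k-n$.

We then let these matrices act on $R^n$, as covariances of Gaussian vectors. The replica free energy of the SK model becomes a continuous function on a compact space, and the known formula becomes its global minimum. Finally, we identify the covariances of size zero with the stochastically stable arrays (Theorem \ref{stable}). This proves two conjectures of Arguin and Chatterjee \cite{ArC}, in the version where all powers of the overlap are used. Earlier work is discussed in Section \ref{other}.

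\section{The case of matrices with real $n$}

All our matrices are symmetric, with $Q_{aa}=1$ and $|Q_{ab}|\le1$.

Let us start from an example. Divide $n$ indices into blocks of size $m$. The fraction of the pairs of distinct indices that fall in one block is $(m-1)/(n-1)$. This number lies in $[0,1]$ precisely when $m$ is between $1$ and $n$, which is the usual rule. Larger sets of indices give further conditions. For $n=5/2$ and $m=2$ the pairs cause no trouble, but the fraction of the triples that meet three blocks is
\[
\frac{(n-m)(n-2m)}{(n-1)(n-2)}=-1 .
\]
We shall call matrix anything that passes all the tests of this kind.

\subsection{The construction of the space}

Let $B$ be a finite set of positive integers, used as names of indices. A {\sl diagram} over $B$ is a finite multigraph without loops whose vertex set contains $B$. The vertices in $B$ are called free; the others are called summed and carry no name. An edge stands for a factor $Q$, so that the path $a-c-b$, with $c$ summed, stands for $\sum_cQ_{ac}Q_{cb}$. Diagrams are multiplied by gluing them along $B$, and their real linear combinations form a commutative algebra $\A_B$. By adding isolated free vertices we have $\A_B\subset\A_A$ for $B\subset A$.

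For $c\notin B$ and $f\in\A_{B\cup c}$, we get $\Sigma_cf\in\A_B$ by declaring $c$ summed. For $b\in B$, we get $f_{c\to b}\in\A_B$ by merging $c$ with $b$ and erasing the loops.

An ordinary matrix $Q$ gives a value $H(Q)$ to each multigraph $H$ with all vertices summed. We use as its coordinates the numbers $\tau_Q(H)=H(Q)/n$, with $H$ connected.

Now let $n$ be real, and let $\tau$ be any real function on connected multigraphs that equals $1$ on the single vertex. If $H$ has components $H_1,\dots,H_r$, with $r\ge1$, put
\[
\Lambda(H)=n^{r-1}\tau(H_1)\cdots\tau(H_r).
\]
For $B\neq\emptyset$ define a linear functional on $\A_B$ by
\begin{equation}\label{mob}
\Lambda_B(f)=\sum_\pi\Lambda(f/\pi)\prod_{S\in\pi}(-1)^{|S|-1}(|S|-1)! .
\end{equation}
Here $\pi$ runs over the partitions of $B$, and $f/\pi$ is obtained by merging each class, erasing the loops and summing all vertices. For an ordinary matrix, (\ref{mob}) is the inclusion--exclusion formula for $1/n$ times the sum of $f$ over {\sl distinct} values of the free indices. For every $\tau$ it gives
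\begin{align}
\Lambda_{B\cup c}(f)&=\Lambda_B\Big(\Sigma_cf-\sum_{b\in B}f_{c\to b}\Big),\label{rec}\\
\Lambda_B(Hf)&=n\Lambda(H)\Lambda_B(f),\label{mult}
\end{align}
where $H$ is non-empty and has no free vertices. In particular, if $|B|=k$,
\[
\Lambda_B(1)=C_k\equiv(n-1)(n-2)\cdots(n-k+1),\qquad C_1=1 .
\]

\begin{definition}
The space $\M_n$ consists of the functions $\tau$ such that, for all non-empty $B$, all $f\in\A_B$ and all $a\ne b$ in $B$, the numbers
\begin{equation}\label{ax}
\Lambda_B(f^2)\qquad\mbox{and}\qquad\Lambda_B\big((1-Q_{ab}^2)f^2\big)
\end{equation}
belong to $C_{|B|}\cdot[0,\infty)$. Its topology is that of pointwise convergence.
\end{definition}

\subsection{Random indices}

The next lemma gives a meaning to the choice of distinct indices at random.

\begin{lemma}\label{prob}
Let $\tau\in\M_n$, where $n$ is not a positive integer. The diagrams can be realized as bounded random variables on one probability space, in a way that respects sums and products, with $\E f=\Lambda_B(f)/C_{|B|}$. Their joint law is unique and is invariant under permutations of the names of the indices. If $\F_A$ is the $\sigma$-field generated by $\A_A$, then for $A\ne\emptyset$, $c\notin A$ and $f\in\A_{A\cup c}$,
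\begin{equation}\label{key}
\Sigma_cf=\sum_{a\in A}f_{c\to a}+(n-|A|)\,\E[f\mid\F_A].
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{rec}) and (\ref{mult}) the functionals $\E=\Lambda_B/C_{|B|}$ are compatible with the inclusions of the algebras, and for $g\in\A_A$
\begin{equation}\label{keyw}
\E[g\,\Sigma_cf]=\sum_{a\in A}\E[gf_{c\to a}]+(n-|A|)\E[gf].
\end{equation}
Let $f$ be a diagram over $A$. We use (\ref{keyw}) to remove the summed vertices of $f^2$ one at a time. This writes $\E[g^2f^2]$ as a linear combination, with coefficients independent of $g$, of terms $\E[g^2M]$, where $M$ is a product of entries of $Q$. By (\ref{ax}) we have $\E[g^2M^2]\le\E[g^2]$, and then $|\E[g^2M]|\le\E[g^2]$ by Cauchy--Schwarz. Hence $\E[g^2f^2]\le K_f\E[g^2]$ for some constant $K_f$.

The countably many diagrams over $A$ therefore act as bounded, commuting, self-adjoint operators on the Hilbert space defined by the scalar product $\E[gg']$ on $\A_A$. Their joint spectral measure in the vector $1$ is the required law over $A$. It has compact support, so its moments determine it. These laws are thus consistent and permutation invariant, and Kolmogorov's theorem joins them. Since $\A_A$ is dense in $L^2(\F_A)$, (\ref{keyw}) gives (\ref{key}).
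\end{proof}

We call $(Q_{ab})_{a,b\ge1}$, with unit diagonal, the {\sl array} of $\tau$. Its law determines $\tau$, because the inversion of (\ref{mob}) gives
\begin{equation}\label{inv}
\tau(H)=\sum_\pi C_{|\pi|}\,\E\prod_{uv}Q_{\pi(u)\pi(v)} .
\end{equation}
The product is over the edges of $H$, the sum is over the partitions of its vertices, and $\pi(u)$ is the number of the class of $u$.

\subsection{The points of the space}

Let $0\le n<1$. Denote by $\Y_n$ the set of positive measures $\kappa(dx,dq)$ on $[n,1]\times[-1,1]$ whose first marginal is $dx$ (Young measures). It is compact in the weak topology. A function $q(x)$ is identified with $dx\,\delta_{q(x)}(dq)$.

Step functions are dense in $\Y_n$. To see this, cut $[n,1]$ into short intervals, approximate on each of them the mean law of $q$ by a finitely supported law, and lay out its values on subintervals. A general $\kappa$ is thus a limit of functions that may oscillate faster and faster.

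Consider a rooted tree with leaves $1,\dots,k$. Each branch point $v$ has $d_v\ge2$ children, a level $x_v\in(n,1)$ and a mark $q_v$, and the levels increase strictly towards the leaves. We give these trees the weight
\begin{equation}\label{tree}
\frac1{|C_k|}\prod_v(d_v-2)!\;x_v^{\,d_v-2}\,\kappa(dx_v,dq_v).
\end{equation}
Let $x_{ab}$ and $Q_{ab}$ be the level and the mark of the point where the paths to $a$ and $b$ separate. We shall check that this defines the law $P_\kappa$ of an infinite exchangeable array $(Q_{ab})$. Let $\tau_\kappa$ be given by (\ref{inv}) with this law. For a step function, $\tau_\kappa$ will turn out to be the usual analytic continuation of a hierarchical matrix.

\begin{theorem}\label{main}
\begin{enumerate}
\item[(a)] If $n$ is a positive integer, $Q\mapsto\tau_Q$ identifies $\M_n$ with the set of ordinary $n\times n$ matrices modulo permutations of the indices.
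\item[(b)] If $n>1$ is not an integer, $\M_n$ consists of the replica symmetric matrices: $Q_{ab}=q$ for all $a\ne b$, with a constant $q\in[-1,1]$.
\item[(c)] If $0<n<1$, the map $\kappa\mapsto\tau_\kappa$ is a homeomorphism of $\Y_n$ onto $\M_n$.
\item[(d)] The points of $\M_0$ are the averages $\int\tau_\kappa\,\Pi(d\kappa)$, with $\Pi$ a probability measure on $\Y_0$. The point determines $\Pi$.
\item[(e)] If $n<0$, every ordinary matrix, of any size, occurs with positive probability as a principal submatrix of the array of some point of $\M_n$.
\end{enumerate}
\end{theorem}

The proof takes the next two sections. It uses no result from the theory of spin glasses.

\section{Building the matrices}

\subsection{A finite number of steps}\label{steps}

Let $n=m_0,m_1,\dots,m_{r+1}=1$ be integers with large integer ratios $m_i/m_{i+1}$. Group the indices in nested blocks, those of generation $i$ having size $m_i$. Put $Q_{ab}=q_i$ if the smallest block containing $a\neq b$ has generation $i$. The {\sl pattern} $\omega$ of $k$ distinct indices is the list of these generations for all their pairs.

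Suppose that we add one more index. It falls in a smallest block already occupied, say of generation $i$. If this block has $d\ge1$ occupied sub-blocks, there are
\begin{equation}\label{factor}
m_i-d\,m_{i+1}
\end{equation}
choices, and they all give the same new pattern. Two facts follow by induction. The number of $k$-tuples with pattern $\omega$ is $nW_\omega$, where $W_\omega$ is a product of $k-1$ factors (\ref{factor}). The value of a diagram on such a tuple is a polynomial $f(\omega)$ in the $m_i$ and the $q_i$. Taking $k=1$, we see that $\tau(H)$ is also a polynomial: it is the value of $H$ with any one vertex made free. Moreover
\begin{equation}\label{poly}
(fg)(\omega)=f(\omega)g(\omega),\qquad
\Lambda_{\{1,\dots,k\}}(f)=\sum_\omega W_\omega f(\omega).
\end{equation}
These identities between polynomials hold for all large integer ratios, and so they hold for all real $m_0,\dots,m_r$.

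Take now $0\le n=m_0<m_1<\dots<m_{r+1}=1$. Each factor (\ref{factor}) is negative, so $W_\omega/C_k>0$, and (\ref{poly}) gives (\ref{ax}). We have found a point of $\M_n$, in whose array the pattern $\omega$ has probability $W_\omega/C_k$. For $r=0$ there is one pattern and $W_\omega=C_k$. Hence the replica symmetric matrices belong to $\M_n$ for every $n$.

The same argument proves (e). Given an ordinary $p\times p$ matrix $R$, take $p$ blocks of size $n/p$, and put $Q_{ab}=R_{ij}$ when $a$ is in block $i$ and $b$ is in block $j$. A pattern now says in which block each index lies. Its weight $W_\omega$ is $1/p$ times a product of $k-1$ factors $n/p-d$, with $d\ge0$. For $n<0$ these factors are negative, so $W_\omega/C_k>0$ for every pattern. The pattern with one index in each block produces $R$.

\subsection{An infinite number of steps}\label{infinite}

Let $0\le n<1$ and $\kappa\in\Y_n$. Draw the tree with its leaves at level $1$ and with a stem that goes down to level $n$. A new leaf can be attached in two ways:
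\begin{itemize}
\item to an existing branch point $v$, with weight $(d_v-1)x_v$;
\item to a new branch point $(x,q)$, on any edge that crosses the level $x$, with weight $\kappa(dx,dq)$.
\end{itemize}
If a point of an edge has level $x$ and has $j$ leaves above it, the total weight above it is $j-x$. This is clear on the edge that ends in a leaf, and it passes through a branch point because
\[
\sum_{i=1}^{d_v}(j_i-x_v)+(d_v-1)x_v=\sum_ij_i-x_v .
\]
So the total weight for a tree with $k$ leaves is $k-n$. Dividing by $k-n$ we get a Markov chain of growing trees, whose law at time $k$ is (\ref{tree}). This expression is symmetric in the leaves, so $P_\kappa$ exists and is exchangeable.

Let $v$ be an ancestor of the leaf $a$. The new leaf separates from $a$ at $v$ with weight $(d_v-1)x_v+\sum_i(j_i-x_v)$, where the sum is over the children that do not lead to $a$. This equals the number of old leaves that separate from $a$ at $v$. With $y_{ab}=(x_{ab},Q_{ab})$ we obtain
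\begin{equation}\label{treeurn}
(k-n)\,\PP(y_{a,k+1}\in\cdot\mid\mbox{tree at time }k)=\kappa+\sum_{b\le k,\ b\ne a}\delta_{y_{ab}} .
\end{equation}

\begin{lemma}\label{embed}
The map $\kappa\mapsto\tau_\kappa$ is a continuous injection of $\Y_n$ into $\M_n$, and the array of $\tau_\kappa$ has law $P_\kappa$. If $H$ is obtained by gluing $H_1$ and $H_2$ at one vertex, then $\tau_\kappa(H)=\tau_\kappa(H_1)\tau_\kappa(H_2)$.
\end{lemma}

\begin{proof}
Let first $q(x)=q_i$ on $(m_i,m_{i+1})$. Say that two leaves are in the same block of generation $i$ if $x_{ab}>m_i$. Take a block of generation $i$ with $j$ leaves and $d$ sub-blocks. The new leaf joins it, and none of the sub-blocks, with weight
\[
(j-m_i)-(j-d\,m_{i+1}),
\]
which is the opposite of (\ref{factor}). So $P_\kappa$ is the law found in Section \ref{steps}, and by (\ref{inv}) $\tau_\kappa$ is the point constructed there. The gluing formula is the first identity in (\ref{poly}), for $k=1$.

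The moments of $P_\kappa$ are continuous in $\kappa$. Indeed the integrands obtained from (\ref{tree}) are bounded, and are continuous outside the null set where two levels coincide. The conditions (\ref{ax}) are closed and step functions are dense. All the claims follow, except injectivity.

For injectivity fix a Borel set $D\subset[-1,1]$ and put $F(x)=\kappa([n,x]\times D)$. When $Q_{12}\notin D$, the entries $Q_{1c}$ and $Q_{2c}$ are both in $D$ exactly when $x_{1c}<x_{12}$ and $Q_{1c}\in D$. So (\ref{treeurn}) gives, for $j\ge0$,
\begin{multline*}
|C_{j+2}|\;\PP\big(Q_{12}\notin D;\ Q_{1c},Q_{2c}\in D\mbox{ for }3\le c\le j+2\big)\\
=\int_n^1F(F+1)\cdots(F+j-1)\,(dx-dF).
\end{multline*}
Hence $P_\kappa$ determines the image $\sigma$ of the measure $dx-dF$ under the map $F$. The total mass of $\sigma$ gives $F(1)$. For $0\le u\le F(1)$ let $\xi(u)=\max\{x:F(x)\le u\}$. Since $F$ is continuous and non-decreasing,
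\[
\sigma([0,u])=\xi(u)-n-u .
\]
Thus $\xi$, and with it $F$, is determined for every $D$.
\end{proof}

\section{There are no other matrices}

\subsection{The case $n\ge1$ and replica equivalence}\label{equiv}

Let $n$ be a positive integer. Ordinary matrices clearly satisfy (\ref{ax}). Conversely let $\tau\in\M_n$ and $A=\{1,\dots,n\}$. As $C_{n+1}=0$, the functional $\Lambda_{A\cup c}$ vanishes on squares, hence everywhere. So (\ref{keyw}) holds without its last term, and the proof of Lemma \ref{prob} realizes $\A_A$ by random variables with $\Sigma_cf=\sum_{a\in A}f_{c\to a}$. Each connected $H$ is then almost surely equal to $H(Q)$, for the random matrix $Q=(Q_{ab})_{a,b\le n}$. By (\ref{mult}) it is also equal to $n\tau(H)$. Therefore $\tau=\tau_Q$ for almost every $Q$. The polynomials $H(Q)$ generate the invariants of the finite group $S_n$, and these separate its orbits. This proves (a).

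From now on $n\ge0$ is not a positive integer. An infinite exchangeable sequence $(f_a)$ satisfies $0\le\E f_1f_2\le\E f_1^2$. So, if
\begin{equation}\label{theta}
\E f_1^2=\theta\,\E f_1f_2,
\end{equation}
then $f_a=0$ when $\theta<1$, and $f_a$ does not depend on $a$ when $\theta=1$.

Take $f_c\in\A_{\{c\}}$ with $\E f_c=0$. By (\ref{mult}) we have $\Sigma_cf_c=n\E f_c=0$ almost surely, and (\ref{key}) reads $f_1=(1-n)\E[f_2\mid\F_{\{1\}}]$. This gives (\ref{theta}) with $\theta=1-n$. We conclude that {\sl a diagram with one free index is constant if $n>0$, and does not depend on the index if $n=0$}. This is the property called replica equivalence.

Let now $n>1$, and put $f_c=Q_{1c}-\E Q_{12}$ for $c\ge2$. Writing (\ref{key}) for $A=\{1\}$ and for $A=\{1,2\}$, we get $f_2=(2-n)\E[f_3\mid\F_{\{1,2\}}]$. This gives (\ref{theta}) with $\theta=2-n<1$. Hence $Q_{1c}$ is constant, and (b) is proved.

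\subsection{Counting indices when $n<1$}

Let $0\le n<1$. For $A\neq\emptyset$ and a new index $c\notin A$ put
\[
\mu_A(\,\cdot\,)=(|A|-n)\,\PP(\,\cdot\mid\F_A).
\]
A {\sl condition over $B$} is a Borel condition on the values of the diagrams over $B\cup c$. We identify it with the random set $D$ of the indices $c\notin B$ that satisfy it. The following rules, like all the statements below, hold almost surely.
\begin{enumerate}
\item[(R1)] $\mu_A$ is a positive measure of total mass $|A|-n$.
\item[(R2)] If $\emptyset\ne B\subset A$ and $D$ is a condition over $B$, then
\[
\mu_A(D)=\mu_B(D)+|D\cap A| .
\]
\item[(R3)] A condition $D$ over $B$ is empty on the event $\mu_B(D)=0$.
\end{enumerate}
The first and the third are properties of conditional probabilities. For the second, take $f\in\A_{B\cup c}$ and subtract (\ref{key}) for $B$ from (\ref{key}) for $A$. The left sides cancel. We find that two random measures, on the compact set of the values of the diagrams over $B\cup c$, have the same moments, so they are equal. As (R2) is an identity between measures, in it the condition $D$ may also contain $\F_A$-measurable parameters.

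If $n=0$, we condition on $\F_{\{1\}}$. By Section \ref{equiv} its generators are permutation invariant and are measurable for every $\F_B$ with $B\neq\emptyset$, so exchangeability and the three rules survive. We use nothing else until the last paragraph of Section \ref{end}. We may therefore assume, for all $0\le n<1$, that $\F_{\{1\}}$ is trivial.

The {\sl type} $t_{ab}$ of an ordered pair is the sequence of the values of all the diagrams over $\{a,b\}$. One of its coordinates is $Q_{ab}$. We have $t_{ba}=\overline{t_{ab}}$ for a fixed involution $s\mapsto\bar s$. Let $\nu$ be $1-n$ times the law of $t_{12}$, and let $w(s)=\nu(\{s\})=w(\bar s)$. Rule (R2) with $B=\{a\}$ gives
\begin{equation}\label{urn}
\mu_A(t_{ac}\in\cdot\,)=\nu+\sum_{b\in A\setminus a}\delta_{t_{ab}} .
\end{equation}

We say that $z$ {\sl separates} $a$ and $b$ if $t_{az}\ne t_{bz}$. Two indices of $A$ are {\sl twins} in $A$ if no other index of $A$ separates them. The next lemma is the count announced in the introduction.

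\begin{lemma}\label{twins}
Every finite set of at least two indices contains a pair of twins.
\end{lemma}

\begin{proof}
Let $|A|=k\ge3$, and consider the event that $A$ has no twins. For $b\in A$ let $T_b$ be the condition
\[
t_{cz}=t_{bz}\quad\mbox{for all }z\in A\setminus b .
\]
It is a condition over $A\setminus b$, with parameters, and $c=b$ satisfies it. So $\mu_A(T_b)\ge1$ by (R2). An index outside $A$ cannot satisfy both $T_b$ and $T_{b'}$, since $b$ and $b'$ would then be twins.

Fix $a\in A$ and put $B=A\setminus a$. Let $U$ be the condition that $c$ has no twin in $B\cup c$. This is a condition over $B$, without parameters, and $a$ satisfies it. Hence $\mu_B(U)>0$ by (R3), and $\mu_A(U)>1$ by (R2). An index $c\notin A$ that satisfies $T_b$, with $b\in B$, is a twin of $b$ in $B\cup c$, and so it is not in $U$. By (R1),
\[
k-n\ \ge\ \mu_A(U)+\sum_{b\in B}\mu_A(T_b)\ >\ k .
\]
This is impossible for $n\ge0$.
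\end{proof}

\subsection{The appearance of the tree}

Define the {\sl interior} of a pair and its mass by
\[
I(a,b)=\{z:\ t_{az}\ne t_{ab},\ t_{zb}\ne t_{za}\},\qquad
\ell(t_{ab})=\mu_{\{a,b\}}(I(a,b)).
\]
By exchangeability the function $\ell$ is the same for all pairs. If $z\in I(a,b)$, the twins in $\{a,b,z\}$ must be $a$ and $z$, so $t_{zb}=t_{ab}$. We shall see that $I(a,b)$ is an open ball with center $a$, and that $\ell$ can serve as a distance.

\begin{lemma}\label{sphere}
If $t_{ab}=t_{ab'}\ne t_{az}$, then $t_{zb}=t_{zb'}$.
\end{lemma}

\begin{proof}
Put $A=\{a,b,b'\}$ and consider the event $t_{ab}=t_{ab'}$. Call $s$ the common value. If $t_{az}\ne s$, then $t_{zb}$ equals $s$ for $z\in I(a,b)$ and equals $t_{za}$ otherwise. So it is enough to show that
\[
D=I(a,b)\setminus I(a,b')\qquad\mbox{and}\qquad D'=I(a,b')\setminus I(a,b)
\]
are empty. Neither interior meets $A$, so by (R2) both have $\mu_A$-mass $\ell(s)$. Hence $D$ and $D'$ have the same mass $\delta$. By (R2) again, two new indices satisfy $z\in D$ and $z'\in D'$ with conditional probability $\delta^2/((3-n)(4-n))$. When this happens,
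\[
t_{zb}=s\ne t_{za}=t_{zb'},\qquad t_{z'b'}=s\ne t_{z'a}=t_{z'b} .
\]
Then all the ten pairs in $\{a,b,b',z,z'\}$ are separated:
\begin{center}
\begin{tabular}{l|ccccc}
pair & $bz,\,bz',\,b'z,\,b'z'$ & $ab,\,bb'$ & $ab'$ & $az',\,zz'$ & $az$\\ \hline
separated by & $a$ & $z$ & $z'$ & $b$ & $b'$
\end{tabular}
\end{center}
Lemma \ref{twins} forces $\delta=0$, and (R3) concludes the proof.
\end{proof}

\begin{lemma}\label{sym}
The types are symmetric: $t_{ab}=t_{ba}$.
\end{lemma}

\begin{proof}
Let $\Delta=\{s:s\ne\bar s\}$. Write $s=t_{ab}$ and $\mu=\mu_{\{a,b\}}$, and put $U=\{c:t_{ac}=s\}$, $V=\{c:t_{cb}=s\}$. By (\ref{urn}) both sets have mass $1+w(s)$. The mass of $U\cap V$ is a function of $s$, and
\[
\int_\Delta\mu(U\cap V)\,d\nu\le(1-n)(2-n)\,\PP(t_{ac}=t_{cb}\in\Delta)=\int_\Delta w\,d\nu .
\]
The equality is (\ref{urn}) for the row of $c$, since on this event $t_{cb}=\overline{t_{ca}}\ne t_{ca}$. It follows that
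\[
\int_\Delta\mu(U\cup V)\,d\nu\ge\int_\Delta(2+w)\,d\nu .
\]
But the total mass of $\mu$ is at most $2$. So $\nu$ has no atoms in $\Delta$ and, by (R3), every third index belongs to $U\cup V$ whenever $t_{ab}\in\Delta$.

Suppose that $\nu(\Delta)>0$. By (\ref{urn}), with positive probability $s=t_{ab}$ and $s'=t_{ac}$ are both in $\Delta$ and $s'\notin\{s,\bar s\}$. The last conclusion, applied to the pairs $(a,b)$ and $(a,c)$, gives $t_{cb}=s$ and $t_{bc}=s'$. Then $s'=\bar s$, a contradiction.
\end{proof}

We can now write $I(a,b)=\{z:t_{zb}=t_{ab}\ne t_{az}\}$. If $t_{ab}\ne t_{ac}$, Lemma \ref{twins} shows that $t_{bc}$ is one of these two types. So exactly one of the relations $c\in I(a,b)$ and $b\in I(a,c)$ holds.

\begin{lemma}\label{level}
If $c\in I(a,b)$, then $\ell(t_{ac})<\ell(t_{ab})$.
\end{lemma}

\begin{proof}
Put $s=t_{ab}=t_{cb}$, $s'=t_{ac}\ne s$ and $S=\{z:t_{az}=s'\}$. We claim that
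\begin{equation}\label{incl}
S\cup I(a,c)\subset I(a,b).
\end{equation}
For $z\in S\setminus c$, Lemma \ref{sphere} with center $a$ gives $t_{bz}=t_{bc}=s$, so $z\in I(a,b)$. For $z\in I(a,c)$ we have $t_{cz}=t_{ca}\ne t_{cb}$, and the same lemma with center $c$ gives $t_{bz}=t_{ba}=s$. Moreover $t_{az}\ne s$, since otherwise the lemma with center $a$ would give $t_{cz}=t_{cb}$. This proves (\ref{incl}).

Let $A=\{a,b,c\}$, and let $L$ be the right side of (\ref{incl}) minus the left side. By (R2) the set $I(a,b)$ has $\mu_A$-mass $\ell(s)+1$, while the disjoint sets $S$ and $I(a,c)$ have masses $w(s')+1$ and $\ell(s')$. Therefore
\[
\ell(s)-\ell(s')=w(s')+\mu_A(L)\ge0 .
\]
In the case of equality, $w(s')=0$ and $L$ is empty.

Suppose that equality has positive probability. Off the diagonal, the law of $(t_{ab},t_{ac})$ is a multiple of $\nu\otimes\nu$. By Fubini's theorem the non-atomic part of $\nu$ charges some level set of $\ell$. Then, with positive probability, three indices have distinct types with $a$, all in this level set. By (\ref{incl}) the relation $c\in I(a,b)$ orders them totally. Call them $c,z,b$, with $c\in I(a,z)$ and $z\in I(a,b)$. The pair $c,b$ is a case of equality and $z\in L$, a contradiction.
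\end{proof}

\subsection{The end of the proof}\label{end}

Put $X_{ab}=-\ell(t_{ab})$ and $Y_{ab}=(X_{ab},Q_{ab})$. By Lemma \ref{level}, the remark before it and (\ref{urn}), this symmetric array has two properties:
\begin{enumerate}
\item[(H1)] If $X_{ab}<X_{ac}$, then $Y_{cb}=Y_{ab}$. If $X_{ab}=X_{ac}$, then $Y_{ab}=Y_{ac}$.
\item[(H2)] There is a measure $\rho$ such that, given the entries $Y^{(k)}$ with indices up to $k$, the law of $Y_{a,k+1}$ for $a\le k$ is
\[
\frac1{k-n}\Big(\rho+\sum_{b\le k,\ b\ne a}\delta_{Y_{ab}}\Big).
\]
\end{enumerate}
The next lemma adapts to marked trees the known reconstruction of an ultrametric array from the law of one entry \cite{BR,PanBook}.

\begin{lemma}\label{recon}
If (H1) and (H2) hold, the law of $(Q_{ab})$ is $P_\kappa$ for some $\kappa\in\Y_n$.
\end{lemma}

\begin{proof}
We first show that $\rho$ determines the law of $Y$. Note that (H1) implies $X_{ab}\ge\min(X_{ac},X_{bc})$. Condition on $Y^{(k)}$, put $c=k+1$, and let $K$ be the set of the $a\le k$ that maximize $X_{ac}$. If $a\in K$, then by (H1) $Y_{cb}$ equals $Y_{ab}$ when $X_{ab}<X_{ac}$, and equals $Y_{ac}$ otherwise. So the pair $(a,Y_{ac})$ determines the new row, and also $|K|$. Since $\sum_a1_{\{a\in K\}}/|K|=1$, it is enough to compute the probabilities of the events $\{a\in K,\ Y_{ac}\in D\}$.

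The event $a\notin K$ is the union of the events $E_b=\{X_{bc}>X_{ba}\}$, with $b\le k$ and $b\ne a$. On $E_b$ we have $Y_{ac}=Y_{ab}$. The events $E_b$ and $E_{b'}$ coincide if $X_{bb'}>X_{ba}$, and they are disjoint otherwise. Hence, taking one $b$ for each distinct event,
\[
\PP(a\in K,\ Y_{ac}\in D)=\PP(Y_{ac}\in D)-\sum_b1_D(Y_{ab})\,\PP(E_b).
\]
All the conditional probabilities on the right are given by (H2). The claim follows by induction on $k$.

Now choose a non-decreasing function $\gamma$ on $(n,1)$ that carries $dx$ to the first marginal of $\rho$. Put
\[
\kappa(dx,dq)=dx\,\rho(dq\mid X=\gamma(x)).
\]
By (H2) the law of $(Y_{12},Y_{13})$ dominates a multiple of $\rho\otimes\rho$. So (H1) shows that $\rho(dq\mid X=\alpha)$ is a point mass whenever $\alpha$ is an atom of the first marginal.

In the tree built from $\kappa$, consider the array $(\gamma(x_{ab}),Q_{ab})$. It satisfies (H2), with the same $\rho$, by (\ref{treeurn}). The first half of (H1) is clear. If $\gamma(x_{ab})=\gamma(x_{ac})$, then either the two branch points coincide, or $\gamma$ is constant on an interval and the common value is an atom. In both cases the marks agree. So this array has the law of $Y$.
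\end{proof}

For $0<n<1$, formula (\ref{inv}) now gives $\tau=\tau_\kappa$. With Lemma \ref{embed} and the compactness of $\Y_n$ this proves (c).

For $n=0$ we have shown that the law of the array given $\F_{\{1\}}$ is $P_\kappa$, for a random $\kappa$. This $\kappa$ is measurable, since $\kappa\mapsto P_\kappa$ is a homeomorphism onto its image. By (\ref{inv}) we get $\tau=\int\tau_\kappa\Pi(d\kappa)$. Conversely all these averages belong to $\M_0$, because at $n=0$ the functionals $\Lambda_B$ are linear in $\tau$. By Lemma \ref{embed} the functions $\kappa\mapsto\tau_\kappa(H)$ span an algebra that contains $1$ and separates the points of $\Y_0$. By the Stone--Weierstrass theorem their integrals determine $\Pi$. This proves (d) and completes the proof of Theorem \ref{main}.

\section{The action on $R^n$}

In this section $0\le n<1$. Let $\M_n^+$ be the closed subset of $\M_n$ on which the array is almost surely positive semidefinite. Its points are the covariance matrices of size $n$, and they are described by the usual order parameter.

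\begin{corollary}\label{psd}
The point $\tau_\kappa$ is in $\M_n^+$ if and only if $\kappa$ is a non-decreasing function $q:[n,1]\to[0,1]$. For $0<n<1$ these are all the points of $\M_n^+$, while $\M_0^+$ consists of their mixtures.
\end{corollary}

\begin{proof}
Let $(x,q)$ and $(x',q')$ be in the support of $\kappa$, with $x<x'$. By (\ref{tree}), with positive probability $2j$ leaves split at a point close to $(x,q)$ into two groups of $j$, whose branch points are all close to $(x',q')$. Evaluate the quadratic form on the vector equal to $1/j$ on one group and to $-1/j$ on the other. For large $j$ the result is as close as we like to $2(q'-q)$, so $q'\ge q$. Using a single group we find that $q'\geq0$ at every point of the support. Hence $\kappa$ is a non-negative, non-decreasing function.

Conversely, for such a function $Q_{ab}=\int_0^11_{\{Q_{ab}>s\}}ds$ is an average of indicators of equivalence relations, and so it is positive semidefinite. The rest follows from Theorem \ref{main}.
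\end{proof}

\subsection{Gaussian integrals and the free energy}

Given the array of $\tau\in\M_n^+$, let $(z_a)$ be centered Gaussian variables with covariance $Q$. They form an exchangeable sequence, so $\langle\varphi\rangle=\lim_kk^{-1}\sum_{a\le k}\varphi(z_a)$ exists for integrable $\varphi$.

For an ordinary Gaussian vector in $R^n$, the mean of $\prod_a(1+u(z_a))$ can be expanded as a sum over sets of distinct indices. For real $n$ and $\sup|u|<1$ the same expansion converges:
\begin{equation}\label{newton}
1+n\sum_{j\ge1}\frac{C_j}{j!}\,\E[u(z_1)\cdots u(z_j)]=\E\langle1+u\rangle^n .
\end{equation}
So we take $\E\langle\varphi\rangle^n$ as the Gaussian integral of $\prod_a\varphi(z_a)$ over $R^n$. The replica functional of the SK model is then defined on the whole of $\M_n^+$:
\[
\mathcal P_n(\tau)=\frac1n\ln\E\langle\varphi\rangle^n-\frac{\beta^2}4\,\tau(\Tr Q^2),\qquad
\varphi(z)=2\cosh(\beta z+h).
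\]
At $n=0$ the expression $n^{-1}\ln\E(\cdot)^n$ means $\E\ln(\cdot)$. Let
\[
Z_N=\sum_{\sigma\in\{\pm1\}^N}\exp\Big(\frac\beta{\sqrt{2N}}\sum_{i,j=1}^NJ_{ij}\sigma_i\sigma_j+h\sum_i\sigma_i\Big),
\]
where the $J_{ij}$ are independent standard Gaussian variables.

\begin{corollary}\label{sk}
For $0\le n<1$,
\[
\lim_{N\to\infty}\frac1{nN}\ln\E Z_N^n=\min_{\tau\in\M_n^+}\mathcal P_n(\tau).
\]
\end{corollary}

\begin{proof}
The value of the limit is known (\cite{T1} for $n=0$; \cite{T2} and \cite[Theorem 2.1]{CGKLM} for $0<n<1$). It is the infimum of
\begin{equation}\label{par}
\Phi(0,h)-\frac{\beta^2}2\int_0^1t\,\zeta([0,t])\,dt
\end{equation}
over the finitely supported probability measures $\zeta$ on $[0,1]$ with $\zeta(\{0\})\ge n$. Here
\[
-\partial_t\Phi=\frac{\beta^2}2\big(\partial_y^2\Phi+\zeta([0,t])(\partial_y\Phi)^2\big),\qquad\Phi(1,y)=\ln(2\cosh y).
\]
These measures are the sums of $n\delta_0$ and of the image of $dx$ under a non-decreasing step function $q:[n,1]\to[0,1]$.

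The function $\mathcal P_n$ is continuous. Indeed the empirical means converge to $\langle\varphi\rangle$ in $L^2$, uniformly in $\tau$, and $y^n$ and $\ln y$ are Lipschitz on $[2,\infty)$. Moreover $\mathcal P_0$ is affine. By Corollary \ref{psd} it remains to show that (\ref{par}) equals $\mathcal P_n(\tau_q)$. The second terms agree, since $\tau_q(\Tr Q^2)=1-\int_n^1q^2dx=2\int_0^1t\,\zeta([0,t])dt$.

For the first terms put $q_{-1}=0$ and $q_{r+1}=1$. Starting from $\psi_{r+2}=\ln\varphi$, define
\[
\psi_i(y)=\frac1{m_i}\ln\E\exp\Big(m_i\psi_{i+1}\big(y+\sqrt{q_i-q_{i-1}}\,\eta\big)\Big),\qquad i=r+1,\dots,0,
\]
with $\eta$ standard Gaussian. The Cole--Hopf transformation gives $\Phi(0,h)=\psi_0(0)$. We must prove that $\psi_0(0)=n^{-1}\ln\E\langle\varphi\rangle^n$.

Replace $\varphi$ by $1+\epsilon u$, with $u\ge0$ bounded. Both sides are real analytic in $\epsilon$ near $[0,1]$. Their Taylor coefficients at $0$ are polynomials in the $m_i$: on the left by the cumulant expansion, and on the right by (\ref{newton}), since the pattern $\omega$ has probability $W_\omega/C_j$. For an ordinary hierarchical matrix both polynomials give the coefficients of $n^{-1}\ln\E\prod_{a\le n}(1+\epsilon u(z_a))$. So they are identical, and the two sides agree at $\epsilon=1$. Finally let $1+u$ increase to $\varphi$.
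\end{proof}

\subsection{Zero-dimensional covariances}

The space $\M_0^+$ has a second description, which does not involve diagrams. By the Dovbysh--Sudakov theorem (see \cite{PanBook}), the off-diagonal entries of an exchangeable positive semidefinite array with unit diagonal can be written as $Q_{ab}=v_a\cdot v_b$. Here the $v_a$ are independent samples from a random probability measure $G$ on the unit ball of a separable Hilbert space.

Let $l_p$ be a centered Gaussian field with covariance $(v\cdot v')^p$, independent of $G$, and put
\begin{equation}\label{tilt}
G^{p,t}(dv)=\frac1Z\exp\Big(\sqrt t\,l_p(v)+\frac t2(1-|v|^{2p})\Big)G(dv),
\end{equation}
where $Z$ is the normalization. We call the array {\sl stochastically stable} \cite{AC,ArC} if its law is unchanged when $G$ is replaced by $G^{p,t}$, for all $t>0$ and all integers $p\ge1$.

\begin{theorem}\label{stable}
The stochastically stable arrays are exactly the arrays of the points of $\M_0^+$. Each of them is ultrametric, and is a mixture of Ruelle cascades in a unique way. The extreme ones are those that satisfy the Ghirlanda--Guerra identities for all $p$.
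\end{theorem}

The proof is in the appendix.

\section{The relation with other approaches}\label{other}

On the algebraic side, Etingof \cite{E} treated rotation invariant integrals over $R^n$, and Deligne \cite{D} constructed the representations of $S_n$ for non-integer $n$. Our diagrams follow Deligne's rule that a free sum is worth $n$. Harman and Snowden \cite{HS} developed a general theory of such generalized counts, which has been applied to colored trees in \cite{CR}. The description of ordinary matrices through multiplicative and positive graph parameters is due to Freedman, Lov\'asz and Schrijver \cite{FLS,S}, and part (a) of Theorem \ref{main} is a result of that kind. Their positivity concerns sums of squares. By asking it of {\sl means over distinct indices} we leave room for all real $n$.

The reading of these means as probabilities is standard in physics \cite{MPV,P2}. The closest idea to our classification is that of Parisi and Ricci-Tersenghi \cite{PRT}. They assumed replica equivalence, and that every diagram with two free indices is a function of $Q_{ab}$. For finitely many values of the entries, they used the positivity of the probabilities to exclude scalene triangles, while some non-ultrametric solutions of their equations remained. Theorem \ref{main} needs none of these three assumptions. Replica equivalence is a consequence, and the type $t_{ab}$ takes the place of $Q_{ab}$.

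On the probabilistic side, the trees (\ref{tree}) at $n=0$ are those of Ruelle \cite{R} and of Bolthausen and Sznitman \cite{BS}, with marks added. Rule (R2) is the urn of Blackwell and MacQueen \cite{BM}, and its case (\ref{urn}) at $n=0$ gives the identities of Ghirlanda and Guerra \cite{GG}. The link between twins and trees is classical for graphs \cite{CLS}.

Panchenko \cite{Pan} proved that a positive semidefinite array satisfying the Ghirlanda--Guerra identities is ultrametric. His proof duplicates a point and ends with an inequality in Hilbert space, and the bound $\mu_A(T_b)\ge1$ is a relative of that duplication. Theorem \ref{main} has different hypotheses. No Hilbert space is available, but the definition provides the urn rule over every finite set. Its conclusion is different as well: the tree is in general hidden, since $Q$ itself need not be ultrametric when $q(x)$ is not monotone.

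The question whether stochastic stability alone implies ultrametricity appears already in \cite{PRT}. Arguin and Aizenman \cite{AA} answered it for finitely many values of the overlap. Theorem \ref{stable}, whose proof uses Panchenko's theorem, removes this restriction. It gives Conjectures 1 and 2 of \cite{ArC} when all $p$ are used. Their first conjecture assumes stability only for $p=1$ and for some infinite set of powers, and we do not prove it in that generality.

Two questions about the space itself remain open. We have not classified $\M_n$ for $n<0$. We have also not constructed an integral over $\M_n$: Corollary \ref{sk} relies on the known value of the limit, and it does not justify the saddle point method for a general replica functional. What we have shown is that, for $0\le n<1$, the set on which physicists look for the saddle point is dense in the space of all covariance matrices of size $n$, up to mixtures at $n=0$.

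\section*{Appendix}

We prove Theorem \ref{stable}. The idea is to let the time $t$ in (\ref{tilt}) play the role of the volume. The ergodic theorem provides a smooth limiting free energy, and the usual convexity argument for the Ghirlanda--Guerra identities \cite{GG,PanBook} can then be applied.

Let the array be stochastically stable. We consider $G$ up to isometries, so that its law is determined by that of the array \cite{ArC}. The Markov kernels $K^p_t\psi(G)=\E_l\psi(G^{p,t})$ preserve this law, and so they are contractions of $L^2$. Let $\Psi^p_t(G)=\E_l\ln Z$. By Jensen's inequality $0\le\Psi^p_t\le t/2$. Applying two independent tilts in either order, we get
\begin{equation}\label{coc}
\Psi^p_t+K^p_t\Psi^{p'}_s=\Psi^{p'}_s+K^{p'}_s\Psi^p_t .
\end{equation}
For $p=p'$ both sides equal $\Psi^p_{t+s}$. Thus $\Psi^p_t=\sum_{j=0}^{t-1}(K^p_1)^j\Psi^p_1$ for integer $t$, and by the mean ergodic theorem
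\[
2\Psi^p_t/t\to e_p(G)\in[0,1]\qquad\mbox{in }L^2\mbox{ as }t\to\infty .
\]
Dividing (\ref{coc}) by $t$ we find $K^{p'}_se_p=e_p$ for all $p'$ and $s$. With stationarity this gives $\E\big(e_p(G^{p',s})-e_p(G)\big)^2=0$. So the whole sequence $e=(e_p)_{p\ge1}$ is almost surely unchanged by each tilt.

Fix $p$. Add to $v$ a standard Gaussian coordinate $\eta$, with law $\mathcal N$, and put
\[
g(v,\eta)=l_p(v)+\eta\sqrt{1-|v|^{2p}},\qquad
F_t(\lambda)=\frac1t\ln\int e^{\lambda\sqrt t\,g}\,d(G\otimes\mathcal N).
\]
For $\lambda>0$, given $G$, the mean of $F_t(\lambda)$ is $\Psi^p_{\lambda^2t}/t$. Its variance is at most $\lambda^2/t$, by the Gaussian Poincar\'e inequality. Hence $F_t(\lambda)\to\lambda^2e_p/2$ in $L^2$.

Let $\langle\cdot\rangle_t$ be the average over independent samples from the measure proportional to $e^{\sqrt t\,g}\,G\otimes\mathcal N$, whose first marginal is $G^{p,t}$. For $0<\delta<1$, Jensen's inequality and $e^{|y|}\le e^y+e^{-y}$ give
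\[
\Big\langle\Big|\frac g{\sqrt t}-e_p\Big|\Big\rangle_t\le\frac{\ln2}{\delta t}+\frac1\delta\max_\pm\big(F_t(1\pm\delta)-F_t(1)\mp\delta e_p\big).
\]
The right side tends to $\delta e_p/2$ in $L^1$. As $\delta$ is arbitrary,
\begin{equation}\label{conc}
\E\big\langle|g/\sqrt t-e_p|\big\rangle_t\to0 .
\end{equation}

Let $f$ be a bounded function of the overlaps of $k$ samples, and let $\chi$ be a bounded function of $e$. Gaussian integration by parts, in $l_p$ and in $\eta_1$, gives
\[
\E\,\chi(e)\Big\langle f\,\frac{g(v_1,\eta_1)}{\sqrt t}\Big\rangle_t
=\E\,\chi(e)\Big\langle f\Big(1+\sum_{b=2}^kQ_{1b}^p-kQ_{1,k+1}^p\Big)\Big\rangle_t .
\]
By (\ref{conc}) we can replace $g/\sqrt t$ by $e_p$, with an error that vanishes as $t\to\infty$. After this replacement neither side depends on $t$, by stationarity and the invariance of $e$. So for the original array
\[
k\,\E[fQ_{1,k+1}^p\mid e]=(1-e_p)\,\E[f\mid e]+\sum_{b=2}^k\E[fQ_{1b}^p\mid e].
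\]
The case $k=1$ shows that $1-e_p=\E[Q_{12}^p\mid e]$. Hence, conditionally on $e$, the array satisfies the Ghirlanda--Guerra identities for every power of the overlap, and therefore for every bounded function of it.

Panchenko's theorem \cite{Pan} states that, for samples from a random measure on the unit ball of a Hilbert space, these identities imply $Q_{ab}\ge\min(Q_{ac},Q_{bc})$ almost surely. So, given $e$, properties (H1) and (H2) hold with $X=Q$ and $n=0$. By Lemma \ref{recon} and Corollary \ref{psd} the conditional law is $P_q$, for a non-decreasing $q\ge0$. The array is thus that of a point of $\M_0^+$.

The same argument shows that every positive semidefinite array that satisfies the identities has a law $P_q$, and each $P_q$ satisfies them by (\ref{treeurn}). These laws are the Ruelle cascades, with an arbitrary overlap distribution, which are known to be stochastically stable \cite{ArC,PanBook}. Their mixtures are then stable too. The uniqueness of the mixture, and with it the description of the extreme points, is Theorem \ref{main}(d). \qed

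\begin{thebibliography}{99}
\bibitem{MPV} M. M\'ezard, G. Parisi and M. A. Virasoro, {\sl Spin Glass Theory and Beyond}, World Scientific (1987).
\bibitem{P} G. Parisi, Two spaces looking for a geometer, Bull. Symbolic Logic {\bf 9}, 181 (2003).
\bibitem{G} F. Guerra, Broken replica symmetry bounds in the mean field spin glass model, Commun. Math. Phys. {\bf 233}, 1 (2003).
\bibitem{T1} M. Talagrand, The Parisi formula, Ann. Math. {\bf 163}, 221 (2006).
\bibitem{Pan} D. Panchenko, The Parisi ultrametricity conjecture, Ann. Math. {\bf 177}, 383 (2013).
\bibitem{ArC} L.-P. Arguin and S. Chatterjee, Random overlap structures: properties and applications to spin glasses, arXiv:1011.1823.
\bibitem{BR} F. Baffioni and F. Rosati, Some exact results on the ultrametric overlap distribution in mean field spin glass models (I), Eur. Phys. J. B {\bf 17}, 439 (2000).
\bibitem{PanBook} D. Panchenko, {\sl The Sherrington--Kirkpatrick Model}, Springer (2013).
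\bibitem{T2} M. Talagrand, Large deviations, Guerra's and A.S.S. schemes, and the Parisi hypothesis, J. Stat. Phys. {\bf 126}, 837 (2007).
\bibitem{CGKLM} H.-B. Chen, A. Guionnet, J. Ko, B. Lacroix-A-Chez-Toine and J.-C. Mourrat, One-sided large deviations for the ground-state energy of spin glasses, arXiv:2603.06368.
\bibitem{AC} M. Aizenman and P. Contucci, On the stability of the quenched state in mean-field spin-glass models, J. Stat. Phys. {\bf 92}, 765 (1998).
\bibitem{E} P. Etingof, Note on dimensional regularization, in {\sl Quantum Fields and Strings: A Course for Mathematicians}, vol. 1, AMS (1999).
\bibitem{D} P. Deligne, La cat\'egorie des repr\'esentations du groupe sym\'etrique $S_t$, lorsque $t$ n'est pas un entier naturel, in {\sl Algebraic Groups and Homogeneous Spaces}, Tata Institute (2007).
\bibitem{HS} N. Harman and A. Snowden, Oligomorphic groups and tensor categories, arXiv:2204.04526.
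\bibitem{CR} T. Can and T. R\"ud, Measures on Cameron's treelike classes and applications to tensor categories, arXiv:2603.03690.
\bibitem{FLS} M. Freedman, L. Lov\'asz and A. Schrijver, Reflection positivity, rank connectivity, and homomorphism of graphs, J. Amer. Math. Soc. {\bf 20}, 37 (2007).
\bibitem{S} A. Schrijver, Graph invariants in the spin model, J. Combin. Theory B {\bf 99}, 502 (2009).
\bibitem{P2} G. Parisi, On the probabilistic formulation of the replica approach to spin glasses, arXiv:cond-mat/9801081.
\bibitem{PRT} G. Parisi and F. Ricci-Tersenghi, On the origin of ultrametricity, arXiv:cond-mat/9905189.
\bibitem{R} D. Ruelle, A mathematical reformulation of Derrida's REM and GREM, Commun. Math. Phys. {\bf 108}, 225 (1987).
\bibitem{BS} E. Bolthausen and A.-S. Sznitman, On Ruelle's probability cascades and an abstract cavity method, Commun. Math. Phys. {\bf 197}, 247 (1998).
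\bibitem{BM} D. Blackwell and J. B. MacQueen, Ferguson distributions via P\'olya urn schemes, Ann. Statist. {\bf 1}, 353 (1973).
\bibitem{GG} S. Ghirlanda and F. Guerra, General properties of overlap probability distributions in disordered spin systems, J. Phys. A {\bf 31}, 9149 (1998).
\bibitem{CLS} D. G. Corneil, H. Lerchs and L. Stewart Burlingham, Complement reducible graphs, Discrete Appl. Math. {\bf 3}, 163 (1981).
\bibitem{AA} L.-P. Arguin and M. Aizenman, On the structure of quasi-stationary competing particle systems, Ann. Probab. {\bf 37}, 1080 (2009).
\end{thebibliography}

\end{document}
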